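# Uniform-in-time propagation of chaos at the optimal rate for the Boltzmann equation with soft potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kac's $N$-particle system for the three-dimensional homogeneous Boltzmann equation without cutoff, in the whole range $-3<\gamma<0$ of soft inverse-power potentials. For Schwartz initial data, the empirical measure converges to the Boltzmann solution at the optimal rate $N^{-1/2}$, uniformly in time. In particular $\sup_{t\ge0}\mathbb E\,\mathcal W_2^2(\mu^N_t,f_t)\le CN^{-1/2}$. We also prove that the fluctuations are Gaussian. For soft potentials, rates were previously known only for $\gamma>-1$ and on bounded time intervals.

## 1. Results

### 1.1 Setting

For $v,v_*\in\mathbb R^3$ and $\sigma\in\mathbb S^2$, put
$$z=v-v_*,\qquad v'=\tfrac12(v+v_*+|z|\sigma),\qquad v'_*=\tfrac12(v+v_*-|z|\sigma),\qquad\cos\theta=\sigma\cdot z/|z|.$$
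The collision kernel satisfies
$$B=|z|^\gamma b(\cos\theta),\quad b\asymp\theta^{-2-2s}\mathbf 1_{\theta\le\pi/2},\quad -3<\gamma<0,\quad 0<s<1,\quad \gamma+2s>-1.\tag{1.1}$$
The restriction to $\theta\le\pi/2$ is the usual symmetrisation. A force $r^{-q}$ gives $\gamma=\frac{q-5}{q-1}$ and $s=\frac1{q-1}$, so (1.1) contains every soft inverse power law, $2<q<5$.

The Boltzmann equation is
$$\partial_tf=Q(f,f),\qquad Q(g,h)=\iint B\,(g'_*h'-g_*h)\,d\sigma\,dv_*.$$
Let $f_0$ be a probability density in the Schwartz class $\mathcal S$, with $\int vf_0=0$ and $\int|v|^2f_0=3$. Let $M$ be the standard Gaussian density. We use the following property of the solution.

> **(H)** $f\in C^1([0,\infty);\mathcal S)$, $f\ge0$, and $\sup_t\int|\nabla f_t|^2/f_t<\infty$.

Property (H) holds for every such $f_0$ when $B$ satisfies the criterion of Imbert, Silvestre and Villani [ISV]. They obtain a global solution, Schwartz for $t>0$, with nonincreasing Fisher information. Regularity up to $t=0$ follows from local existence in weighted Sobolev spaces [HST] and uniqueness of bounded solutions [FG].

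Their criterion holds for every $b$ if $\gamma\ge-2$. For $\gamma<-2$ they prove it for kernels subordinate to the spherical heat kernel, and verify it for inverse power laws by a numerical comparison of angular kernels.

Kac's system has generator
$$\frac1N\sum_{i<j}\int B(v_i-v_j,\sigma)\,[\Psi(\mathbf v^{ij})-\Psi(\mathbf v)]\,d\sigma ,$$
where $\mathbf v^{ij}$ is the configuration after particles $i$ and $j$ collide. It starts from $f_0^{\otimes N}$.

With $B_n=\min(B,n)$ in place of $B$, this is a jump process with bounded rates, reversible for Lebesgue measure. As $n\to\infty$ the Dirichlet forms increase to a form that is finite on $C_c^1$. By monotone convergence of forms [Sim], the densities at time $t$ converge in $L^2$, and hence in $L^1$ by conservation of energy. The limit $F^N_t$ is the solution of Kac's master equation considered here. Every increasing sequence of cutoffs gives the same limit. We write $\mu_t^N=\frac1N\sum_i\delta_{V_i}$, where $(V_i)$ has law $F^N_t$.

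Set $\langle v\rangle=(1+|v|^2)^{1/2}$, $\|h\|_{m,k}=\|\langle v\rangle^kh\|_{H^m}$ and $m_k(\mu)=\int\langle v\rangle^kd\mu$. The space with norm $\|\cdot\|_{m,k}$ is $H^m_k$.

### 1.2 Statements

Assume (1.1) and (H).

**Theorem 1.** For all $\ell\ge0$ and $1\le p<\infty$ there is $C$ such that, for all $N\ge2$,
$$\sup_{t\ge0}\ \big(\mathbb E\,\|\mu^N_t-f_t\|_{-2,\ell}^p\big)^{1/p}\le CN^{-1/2}.$$

**Corollary 2.** Let $F_t^{N,j}$ be the $j$-particle marginal of $F_t^N$. Uniformly in $t\ge0$ and $1\le j\le N$,
$$\mathbb E\,\mathcal W_2^2(\mu^N_t,f_t)+\tfrac1j\,\mathcal W_2^2(F^{N,j}_t,f_t^{\otimes j})\le CN^{-1/2}.$$
Moreover, for every $D$, $\ \mathbb E\,\mathcal W_2^2(\mu^N_t,M)\le C_D\big(N^{-1/2}+(1+t)^{-D}\big)$.

For the last statement, let $L_th=Q(f_t,h)+Q(h,f_t)$, and let $S_{t,r}$ be the solution operator of $\partial_th=L_th$. Write $\Delta\phi=\phi'+\phi'_*-\phi-\phi_*$.

**Theorem 3.** Let $t\ge0$, $\psi\in\mathcal S$ and $\phi_r=S_{t,r}^*\psi$. Then $\sqrt N\langle\mu^N_t-f_t,\psi\rangle$ converges in law to a centred Gaussian with variance
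$$\operatorname{Var}_{f_0}(\phi_0)+\frac12\int_0^t\!\iiint B\,(\Delta\phi_r)^2f_r(v)f_r(v_*)\,d\sigma\,dv\,dv_*\,dr.$$

The rate in Theorem 1 is optimal at every time, since the empirical momentum is conserved and has size $N^{-1/2}$. The rate for $\mathbb E\mathcal W_2^2(\mu_t^N,f_t)$ is optimal in this class of data: it is attained at $t=0$ when the support of $f_0$ has two separated parts.

### 1.3 Previous results

- Xu [X] obtained a finite-time rate for Nanbu's system when $-1<\gamma<0$. That paper lists three shortcomings: it does not treat Kac's system, it does not reach $\gamma\le-1$, and its rate is not sharp.
- Fournier and Mischler [FM] proved propagation of chaos for Kac's system when $-2<\gamma<0$. Tabary [T] did so for $-3<\gamma\le-2$. Neither result has a rate.
- The best rate for Kac's system with soft potentials is due to Liu, Xu and Zhang [LXZ]. For $-1<\gamma<0$ they prove $\sup_{t\le T}\mathbb E\mathcal W_2^2\le C_T(N^{-1/3}+N^{-l})$, where $l\to0$ as $\gamma\to-1$.
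- Uniform-in-time rates are known for Maxwell molecules and hard spheres [MM, CF]. For the Landau–Coulomb equation, Feng and Wang [FW] bound the normalised relative entropy by $CN^{-1}e^{Ct\sqrt{\log N}}$, and uniformly in time by $Ce^{-c(\log N)^{1/5}}$.

Our results remove Xu's three restrictions and the finite time horizon. To our knowledge they give the first rate for $\gamma\le-1$, and the first uniform-in-time estimate and central limit theorem for the Boltzmann–Kac system with any soft inverse power law. Our data are smoother than those of [X, FM, LXZ], but need not be positive or close to equilibrium. We do not treat the Landau equation.

### 1.4 Method

We linearise around $f_t$, in the spirit of [MM, No], and prove a self-improving bound on $\mu_t^N-f_t$ at all frequencies up to $N^{1/4}$. Three facts close the argument.

1. Positivity of $\mu^N_t$ controls all higher frequencies, so no derivative is lost.
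2. The linearised flow is smoothing and decays in time.
3. Collisions with very small relative velocity have an unbounded drift, but their net effect is small by reversibility.

The third point uses the forward–backward martingale decomposition of Lyons and Zheng [LZ], together with a comparison with equilibrium at cost $e^{CN}$, as in the theory of hydrodynamic limits. We use neither a coupling of the dynamics nor the Fisher information of the particle system.

Sections 2–4 are analytic and adapt known techniques. Sections 5–7 contain the new probabilistic argument.

## 2. The collision operator

Put $\mathcal A\phi=\frac12\int B\,\Delta\phi\,d\sigma$, integrating first in the azimuth. Then
$$\langle Q(g,h)+Q(h,g),\phi\rangle=2\iint\mathcal A\phi\;g_*h.$$
The points $v,v',v_*,v'_*$ form a rectangle with sides $|z|\sin\frac\theta2$ and $|z|\cos\frac\theta2$. The azimuthal mean of $v'-v$ is $-z\sin^2\frac\theta2$. By Taylor's formula,
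$$|\Delta\phi|\lesssim\theta|z|^2\sup_{B(v,|z|)}|D^2\phi|,\qquad|\mathcal A\phi|\lesssim|z|^{\gamma+2}\sup_{B(v,|z|)}|D^2\phi|.\tag{2.1}$$
The second bound holds because the azimuthal mean of $\Delta\phi$ obeys the first with $\theta^2$ in place of $\theta$. Both (2.1) and the next lemma hold for $B_n$ too, uniformly in $n\ge1$.

**Lemma 2.1 (Povzner inequality).** If $k\ge8$ and $\mu$ is a probability measure with $m_2(\mu)\le5$ and all moments finite, then
$$\iint_{|z|>1}\mathcal A\langle\cdot\rangle^k\,d\mu\,d\mu\le C_k-c_k\,m_{k+\gamma}(\mu).$$

*Proof.* Let $x=\langle v\rangle^2$, $y=\langle v_*\rangle^2$ and $u=\sin^2\frac\theta2\le\frac12$. Then
$$\langle v'\rangle^2=(1-u)x+uy+Y,\qquad\langle v_*'\rangle^2=ux+(1-u)y-Y,$$
where $Y$ has zero azimuthal mean and $Y^2\le\theta^2xy$.

If $y/x$ is small, convexity in $u$ and Taylor's formula in $Y$ bound the azimuthal mean of $\Delta\langle\cdot\rangle^k$ by $-c\theta^2\langle v\rangle^k$. The case of small $x/y$ is symmetric. If $x\asymp y$ and $|z|>1$, then (2.1) gives $|\mathcal A\langle\cdot\rangle^k|\lesssim\langle v\rangle^{k+\gamma-1}\langle v_*\rangle^2$. So the integral is at most $-c\,m_{k+\gamma}+Cm_2m_{k+\gamma-1}$, and Young's inequality concludes. ∎

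Fix a smooth radial $\chi$ with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$. For $\Lambda\ge1$, let $Q^\Lambda$ and $\mathcal A^\Lambda$ be the operators with kernel $(1-\chi(\Lambda z))B$.

**Lemma 2.2.** For $k\ge0$,
$$\|Q(g,h)\|_{-s,k}\lesssim\|g\|_{0,k+6}\|h\|_{s,k+6}.\tag{2.2}$$
Let $\kappa>0$, $1+2\kappa\le a<2$, $\beta=\frac32+\kappa$ and $\zeta=\frac32+2s+(3-a-2s)_++3\kappa$. Then
$$\|Q^\Lambda(h,h)\|_{-\zeta,k}\lesssim\Lambda^{(a-3-\gamma)_+}\|h\|_{-\beta,k+6}^2.\tag{2.3}$$

*Proof. Step 1: the multiplier.* Consider a kernel $\Phi(z)b$ with $\Phi$ radial and compactly supported. Suppose that $|\nabla^j\hat\Phi(\eta)|\le\langle\eta\rangle^{-a-j}$ for $j\le2$, where $0<a<2$. Bobylev's identity (see [ADVW, AMUXY]) gives
$$\widehat{Q_\Phi(g,h)}(\xi)=c\int\mathfrak q(\xi,\eta)\hat g(\eta)\hat h(\xi-\eta)\,d\eta,\qquad \mathfrak q=\int b\big(\tfrac{\xi}{|\xi|}\cdot\sigma\big)\big[\hat\Phi(\eta-\xi^-)-\hat\Phi(\eta)\big]d\sigma,$$
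with $\xi^-=\frac12(\xi-|\xi|\sigma)$. We claim that
$$|\mathfrak q|\lesssim\langle\xi\rangle^{2s}\langle\eta\rangle^{-a-2s}\quad\text{if }\langle\eta\rangle\le10\langle\xi\rangle,\tag{2.4}$$
$$\mathfrak q=-c'\,\xi\cdot\nabla\hat\Phi(\eta)+O(|\xi|^2\langle\eta\rangle^{-a-2})\quad\text{if }\langle\eta\rangle\ge2|\xi|.\tag{2.5}$$

We have $|\xi^-|=|\xi|\sin\frac\theta2$, and the azimuthal mean of $\xi^-$ is $\xi\sin^2\frac\theta2$. Taylor's formula therefore gives (2.5), as well as the part of (2.4) where $|\xi^-|\le\langle\eta\rangle/2$.

For the remaining part, $\xi^-$ runs over a sphere with surface measure $dS$, and $b\,d\sigma\lesssim|\xi|^{2s}|\xi^-|^{-2-2s}dS$. A ball of radius $r$ has $S$-measure $O(r^2)$, and $a<2$. So the dyadic shell $|\xi^-|\asymp r\gtrsim\langle\eta\rangle$ contributes $O(|\xi|^{2s}r^{-2s}\langle\eta\rangle^{-a})$. Summing over $r$ proves (2.4).

*Step 2: unweighted bounds.* Suppose a bilinear multiplier is bounded by $w(\xi)+w(\eta)+w(\xi-\eta)$ with $w\in L^2$. Then it maps $L^2\times L^2$ to $L^2$, by the inequalities of Young and Cauchy–Schwarz.

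By (2.4) and (2.5), $\langle\xi\rangle^{-s}|\mathfrak q|\langle\xi-\eta\rangle^{-s}$ has such a bound with $w=C\langle\cdot\rangle^{-a-2s}$. Hence $Q_\Phi$ maps $L^2\times H^s$ to $H^{-s}$ if $a+2s>\frac32$.

The symmetrised operator has multiplier $\tilde{\mathfrak q}=\mathfrak q(\xi,\eta)+\mathfrak q(\xi,\xi-\eta)$. As $\nabla\hat\Phi$ is odd, (2.5) gives $|\tilde{\mathfrak q}|\lesssim|\xi|^2\langle\eta\rangle^{-a-2}$ when $\langle\eta\rangle\ge4\langle\xi\rangle$. Otherwise (2.4) applies to both terms. If $a\ge2\beta-2$, it follows that $\langle\xi\rangle^{-\zeta}|\tilde{\mathfrak q}|\langle\eta\rangle^\beta\langle\xi-\eta\rangle^\beta$ has the required bound with $w=C\langle\cdot\rangle^{2\beta-a-\zeta}\in L^2$. So the symmetrised operator maps $H^{-\beta}\times H^{-\beta}$ to $H^{-\zeta}$.

*Step 3: weights.* Split $g$ and $h$ into smooth dyadic pieces $g_i,h_l$ in the variable $v$, and let $\varrho=C2^{\max(i,l)}$. Then $Q(g_i,h_l)$ is supported in $B_\varrho$, and is unchanged if the kernel is multiplied by $\chi(z/\varrho)$.

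A dyadic piece of $|z|^\gamma$ at scale $r$ contributes $O(r^{3+\gamma+j}\langle r\eta\rangle^{-6})$ to $\nabla^j\hat\Phi$. Summing over $r$, the hypothesis of Step 1 holds for $Q$ with $a=\min(3+\gamma,\frac32)$, up to a factor $C\varrho^5$. For $Q^\Lambda$ it holds with any $a\in(0,2)$, up to a factor $C\varrho^5\Lambda^{(a-3-\gamma)_+}$. Apply Step 2 and sum, using $\sum_{i,l}\varrho^{k+5}2^{-(i+l)(k+6)}<\infty$. ∎

We use two results of [ADVW]. The first is the cancellation lemma,
$$\iint B(h'_*-h_*)\,d\sigma\,dv_*=c_B\,h*|\cdot|^\gamma.$$
The second is the coercivity estimate
$$\|H\|_{H^s}^2\lesssim\iiint b\,g_*(H'-H)^2+\|H\|_2^2.$$
It holds uniformly over $g\ge0$ with mass bounded below, and with mass, energy and entropy bounded above.

Let $F$ be a probability density and $e=\langle v\rangle^{2k}$. The cancellation lemma gives
$$2\langle Q(F,h),eh\rangle=-\mathcal D_k+\iiint BF_*h^2(e'-e)+c_B\int(F*|\cdot|^\gamma)\,eh^2,\tag{2.6}$$
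where $\mathcal D_k=\iiint BF_*e'(h'-h)^2$. If $m_2(F)$ and $\|F\|_2$ are bounded, then
$$\|h\|_{s,k+\gamma/2}^2\lesssim\mathcal D_k+\|h\|^2_{0,k+\gamma/2}.\tag{2.7}$$
To see this, apply the coercivity estimate with $H=\langle v\rangle^{k+\gamma/2}h$ and $g=F\mathbf 1_{B_\varrho}$, for a fixed large $\varrho$. For $|v_*|\le\varrho$ we have $\langle v'\rangle\asymp\langle v\rangle$ and $|z|^\gamma\gtrsim\langle v\rangle^\gamma$. Hence $(H'-H)^2\lesssim|z|^\gamma e'(h'-h)^2+\theta^2H^2$, which gives (2.7).

Write $L[F]h=Q(F,h)+Q(h,F)$.

**Lemma 2.3.** Let $F$ range over a set of probability densities that is bounded in $\mathcal S$. There is $k_0\ge6$ such that, for $k\ge k_0$,
$$\langle L[F]h,\langle v\rangle^{2k}h\rangle\le-c_k\|h\|^2_{s,k+\gamma/2}+C_k\|h\|^2_{L^2(B_{\varrho_k})}.$$

*Proof.* By dominated convergence, uniformly in $F$,
$$\lim_{|v|\to\infty}\langle v\rangle^{-2k-\gamma}\iint BF_*(e'-e)\,d\sigma\,dv_*=-d_k,\qquad d_k=\int b\,\big(1-\cos^{2k}\tfrac\theta2\big)d\sigma .$$
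Since $\int b=\infty$, we have $d_k\to\infty$. Also $F*|\cdot|^\gamma\lesssim\langle v\rangle^\gamma$. By (2.6) and (2.7), it is enough to prove
$$\|Q(h,F)\|_{0,k-\gamma/2}\le C\|h\|_{0,k+\gamma/2}+C_k\|h\|_{0,4},\qquad C\text{ independent of }k\ge6.\tag{2.8}$$

Write $Q(h,F)=\iint Bh'_*(F'-F)+c_BF\,(h*|\cdot|^\gamma)$. Use Carleman's variables $v'=v+w$ and $v'_*=u=v+y$, with $w\perp y$ and $|w|\le|y|$ (see [Sil]). In these variables $B\,d\sigma\,dv_*$ has a density that is even in $w$ and comparable to $|y|^{\gamma+2s}|w|^{-2-2s}$. Thus $Q(h,F)(v)=\int\mathsf k(v,u)h(u)\,du$, where
$$|\mathsf k|\lesssim F(v)|y|^\gamma+|y|^{\gamma+2s}\int_{w\perp y,\ |w|\le|y|}\frac{|F(v+w)+F(v-w)-2F(v)|}{|w|^{2+2s}}\,dw.$$

Every contribution decays rapidly in $v$, except that of $F(v\pm w)$ with $|v|\ge10$ and $|v\pm w|\le|v|/10$. In that case $|y|\ge|w|\ge0.9|v|$, so $|u|\ge(0.9\sqrt2-0.1)|v|\ge|v|$ and $|y|\asymp|u|$. The plane of integration lies at distance $|v\cdot y|/|y|$ from the origin. So for every $D$,
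$$|\mathsf k|\le C_D\langle v\rangle^{-D}(|y|^\gamma+|y|^2)+C\,\mathbf 1_{|u|\ge|v|\ge1}\,|u|^{\gamma+2s}|v|^{-2-2s}\big\langle v\cdot y/|y|\big\rangle^{-2}.$$

The first term gives $C_k\|h\|_{0,4}$. Multiply the second by $\langle v\rangle^{k-\gamma/2}\langle u\rangle^{-k-\gamma/2}$. For all $k\ge6$ the result is at most
$$C\,\mathbf 1_{|u|\ge|v|\ge1}\,(|v|/|u|)^4\,|v|^{-2}\big\langle v\cdot y/|y|\big\rangle^{-2}.$$
If $\alpha$ is the angle between $u$ and $v$, then $|v\cdot y|/|y|\ge\frac12|v|\,\big|\cos\alpha-|v|/|u|\big|$. So the last factor has angular mean $O(1/|v|)$. The integrals of this kernel in $u$ and in $v$ are then bounded, and Schur's test gives (2.8). ∎

## 3. Uniform bounds on the solution

**Proposition 3.1.** The family $(f_t)_{t\ge0}$ is bounded in $\mathcal S$, and $f_t\to M$ in $\mathcal S$.

*Proof.* An exponent $x+$ stands for any number larger than $x$. By (H), $f_t$ is bounded in $W^{1,3/2}\subset L^3\cap H^{1/2}$.

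*Step 1: moments.* By the Cauchy–Schwarz and Hardy inequalities,
$$\int_{|z|\le1}|z|^{-1}f_*\,dv_*\lesssim\Big(\int_{B(v,1)}f\Big)^{1/2}\lesssim\langle v\rangle^{-1}.$$
With (2.1) and Lemma 2.1, this gives $\frac d{dt}m_k\le C-c\,m_{k+\gamma}+Cm_{k-3}\le C_k$ for all $k\ge8$. By interpolation, $m_k(f_t)+\|f_t\|_{0,k}\lesssim(1+t)^{0+}$ for every $k$.

*Step 2: derivatives.* Fix an integer $m\ge1$ and let $Y=1+\|f\|_{m+s,\gamma/2}$. Interpolate between $H^{1/2}$, $H^{m+s}_{\gamma/2}$ and a heavily weighted $L^2$ space. For $0\le j<m+s$ and every $k$, this gives
$$\|f\|_{j,k}\lesssim(1+t)^{0+}\,Y^{\vartheta(j)+},\qquad\vartheta(j)=\frac{(j-1/2)_+}{m+s-1/2}.$$

Let $g=\partial^\alpha f$ with $|\alpha|\le m$. If $\gamma>-2$, then $f*|\cdot|^\gamma$ is bounded. If $\gamma\le-2$, it is bounded in $L^3+L^\infty$, while $s>\frac12$ and $H^{1/2}\subset L^3$. In both cases (2.6) and (2.7) give, for some $s'<s$,
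$$\langle Q(f,g),g\rangle\le-c\|g\|^2_{s,\gamma/2}+C\|g\|^2_{H^{s'}}.$$
By (2.2), the other terms in Leibniz' formula for $\langle\partial^\alpha Q(f,f),g\rangle$ are at most $C\|f\|_{j,8}\|f\|_{m-j+s,8}Y$, with $1\le j\le m$. Since $\vartheta(j)+\vartheta(m-j+s)<1$,
$$\tfrac d{dt}\|f\|_{H^m}^2+\|f\|^2_{H^m}\le-cY^2+C(1+t)^{0+}Y^{2-c}\lesssim(1+t)^{0+}.$$
So every Schwartz seminorm of $f_t$ is $O((1+t)^{0+})$.

*Step 3: convergence.* Let $t$ be large. By the H-theorem, there is a time in $[t/2,t]$ at which
$$\iiint B\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2\lesssim1/t.$$
At that time, let $\bar F$ be the average of $f\otimes f$ over rotations of $z$ with $v+v_*$ fixed. By Cauchy–Schwarz and Step 1, $\|f\otimes f-\bar F\|_1\le\varepsilon:=Ct^{-1/3}$.

Under $\bar F$ the vector $z$ is isotropic, so the covariance matrix of $f$ is $I+O((\varepsilon m_4)^{1/2})$. The Fourier transform of $\bar F$ at $(\xi,\eta)$ depends only on $\xi+\eta$ and $|\xi-\eta|$. Hence
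$$|\hat f(\xi+\eta)-\hat f(\xi)\hat f(\eta)|\le2\varepsilon\qquad\text{whenever }\xi\perp\eta .$$
For $\hat M$ the left side vanishes.

Split $\xi$ into two orthogonal vectors of equal length, and iterate this $j$ times. Expand $\hat f-\hat M$ by Taylor's formula at the resulting $2^j$ vectors, which have length $2^{-j/2}|\xi|$. This gives
$$|\hat f-\hat M|(\xi)\lesssim2^j\varepsilon+(\varepsilon m_4)^{1/2}|\xi|^2+2^{-j/2}m_3|\xi|^3.$$
Taking $2^j\asymp\varepsilon^{-2/3}$ yields $\|f-M\|_{H^{-5}}\lesssim t^{-1/10}$.

By interpolation with Step 2, all Schwartz seminorms of $f-M$ are $O(t^{-c})$ at this time. So is the relative entropy $\int f\log(f/M)$, with a smaller $c$. The relative entropy is nonincreasing, so Pinsker's inequality gives $\|f_t-M\|_1\lesssim t^{-c/2}$. A last interpolation with Step 2 concludes. ∎

## 4. The linearised equation

Let $\mathcal H^m=\bigcap_kH^m_k$. An operator is bounded from $\mathcal H^m$ to $\mathcal H^{m'}$ if each norm $\|\cdot\|_{m',\ell}$ of the image is controlled by some norm $\|\cdot\|_{m,k}$. Let $\Pi h$ be the element of $\operatorname{span}\{M,v_iM,|v|^2M\}$ with the same mass, momentum and energy as $h$. Thus $\Pi L[F]=0$.

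**Proposition 4.1.** Let $m\in\mathbb R$, $\vartheta\in[0,1]$ and $\ell,D\ge0$. There are $k$ and $C$ such that, for all $0\le r<t$,
$$\|S_{t,r}h\|_{m,\ell}\le C\|h\|_{m,k},\qquad\|S_{t,r}(1-\Pi)h\|_{m+2s\vartheta,\ell}\le\frac{C\,\|h\|_{m,k}}{(t-r)^{\vartheta}(1+t-r)^{D}}.$$

*Proof. Step 1: bounded time intervals.* Consider $\partial_th=L_th+g$ on an interval of bounded length starting at $r$. We show that, uniformly in $r$,
$$(h_r,g)\mapsto h\quad\text{is bounded from }\mathcal H^m\times L^2_t\mathcal H^{m-s}\text{ to }C_t\mathcal H^m\cap L^2_t\mathcal H^{m+s}.\tag{4.1}$$

For $m=0$, Lemma 2.3 and J.-L. Lions' existence theorem give a solution in $L_t^2H^s_{k+\gamma/2}$ for each large $k$. By (2.2), $\partial_th\in L^2_tH^{-s}_{k-8}$. This justifies the energy identity with weight $k-8$, which gives uniqueness and (4.1).

For other $m$ we use the identity
$$\partial_iL[F]h=L[F]\partial_ih+L[\partial_iF]h.$$
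With (2.2), it shows that $L[F]$ is bounded from $\mathcal H^{m+s}$ to $\mathcal H^{m-s}$ for $F\in\mathcal S$ and $m\in\mathbb Z$. Its version for difference quotients takes (4.1) from $m$ to $m+1$.

To go from $m$ to $m-1$, write the data as $(h^0,g^0)+\sum_{i=1}^3\partial_i(h^i,g^i)$, where each pair has one more derivative. Let $u^i$, $1\le i\le3$, be the solution with data $(h^i,g^i)$. Let $u^0$ be the solution with data $(h^0,\,g^0-\sum_iL[\partial_if]u^i)$. Then $u^0+\sum_i\partial_iu^i$ is the required solution.

Interpolation gives (4.1) for real $m$. By density, $\partial_rS_{t,r}=-S_{t,r}L_r$ on each $\mathcal H^m$. Differentiating $S_{t,r}h_r$ in $r$ then gives uniqueness in $C_t\mathcal H^m$.

Applying (4.1) twice, for suitable $k'$ and $k$,
$$(t-r)\|S_{t,r}h\|^2_{m+s,\ell}\lesssim\int_r^t\|S_{u,r}h\|^2_{m+s,k'}\,du\lesssim\|h\|^2_{m,k}.$$
By iteration and interpolation, $S_{t,r}$ gains $2s\vartheta$ derivatives at cost $(t-r)^{-\vartheta}$, for every $\vartheta\ge0$.

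*Step 2: at equilibrium.* Suppose that $\partial_th=L[M]h+g$ and $\Pi h\equiv0$. We claim that, uniformly in $r<t$,
$$\int_r^t\|h\|_2^2\lesssim X:=\|h_r\|_{0,k_0}^2+\int_r^t\|g\|^2_{-s,k_0+2}.\tag{4.2}$$
We use Caflisch's splitting [Caf]; see also [GMM]. For large $A$ and $\varrho$, write $h=h_1+h_2$, where
$$\partial_th_1=(L[M]-A\mathbf 1_{B_\varrho})h_1+g,\qquad\partial_th_2=L[M]h_2+A\mathbf 1_{B_\varrho}h_1,\qquad h_2(r)=0.$$
Lemma 2.3 gives $\int_r^t\|h_1\|^2_{0,4}\lesssim X$.

The second equation is solved in $L^2(M^{-1})$, using the Friedrichs extension of $L[M]$. The classical coercivity estimate [Mo] states that
$$-\int u\,L[M]u\;M^{-1}\ge c\int|(1-\Pi)u|^2\langle v\rangle^\gamma M^{-1}.$$
Since $\Pi h_2=-\Pi h_1$, we get $\frac d{dt}\int h_2^2M^{-1}\le-c\|h_2\|_2^2+C\|h_1\|^2_{0,4}$. This proves (4.2).

*Step 3: decay.* Let $h_t=S_{t,r}h_r$ with $\Pi h_r=0$, and let $k\ge k_0+10$. Apply (4.2) with $g=L[f_t-M]h$. By (2.2) and Proposition 3.1, $\|g\|_{-s,k_0+2}\le o(1)\|h\|_{s,k+\gamma/2}$ as $r\to\infty$. Together with Lemma 2.3 this gives, for large $r$,
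$$\sup_{t\ge r}\|h_t\|^2_{0,k}+\int_r^\infty\|h_t\|^2_{s,k+\gamma/2}\,dt\lesssim\|h_r\|^2_{0,k}.$$
Lemma 2.3 and Gronwall's lemma extend this to all $r\ge0$. Therefore
$$(t-r)\|h_t\|^2_{0,k}\lesssim\int_r^t\|h_u\|^2_{0,k}\,du\lesssim\|h_r\|^2_{0,k+2}.$$
Iterating gives decay at any polynomial rate. Using Step 1 on the first and last unit of time proves the second inequality of the proposition. The first then follows from $S_{t,r}\Pi h=\Pi h+\int_r^tS_{t,u}L_u\Pi h\,du$. ∎

The function $\partial_tf$ solves the linearised equation, and $\Pi\partial_tf=0$. Hence
$$\|f_t-M\|_{m,k}\lesssim(1+t)^{-D}\qquad\text{for all }m,k,D.\tag{4.3}$$

## 5. Reversibility and fast particles

From now on $\mathbf V_t$ is the process with kernel $B_n$, and $\mu_t$ is its empirical measure. Constants do not depend on $N$, $n$ or $t$. A quantity is *negligible* if it is $O(N^{-D})$ for every $D$.

The ball $\mathcal K=\{\sum|v_i|^2\le4N\}$ is invariant. We also write $\mathcal K$ for the event $\{\mathbf V_0\in\mathcal K\}$, whose complement has negligible probability. The uniform law $\pi$ on $\mathcal K$ is reversible. Since $f_0$ is bounded and $|\mathcal K|\le C^N$,
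$$f_0^{\otimes N}\mathbf 1_{\mathcal K}\le e^{C_0N}\pi.\tag{5.1}$$

**Lemma 5.1.** Let $w(r,\mathbf v,\mathbf v')$ be antisymmetric in $(\mathbf v,\mathbf v')$, with $|w|\le1$. Put
$$J_u=\sum_{r\le u}w(r,\mathbf V_{r-},\mathbf V_r),\qquad\Gamma_t=\int_0^t\frac1N\sum_{i<j}\int B_n\,w(r,\mathbf V_r,\mathbf V_r^{ij})^2\,d\sigma\,dr.$$
There is $C_1$, depending only on $f_0$, such that for each $t$,
$$\mathbb P\big(\mathcal K,\ \sup_{u\le t}|J_u|>2\Gamma_t+C_1N\big)\le4e^{-2N}.$$

*Proof.* First start the process from $\pi$. Let $A$ be the compensator of $J$, and let $X=J-A$. Since $e^x-1-x\le x^2$ for $|x|\le1$, the processes $e^{\pm X-\Gamma}$ are supermartingales. So $\sup_{u\le t}|X_u|\le\Gamma_t+x$, except with probability $2e^{-x}$.

The time reversal of the process on $[0,t]$ has the same law. By antisymmetry, the corresponding martingale for the reversed process is
$$\hat X_u=-(J_t-J_{t-u})-(A_t-A_{t-u}),$$
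and it obeys the same bound. The compensator cancels in the identity $2J_u=X_u-\hat X_t+\hat X_{t-u}$. Take $x=(C_0+2)N$ and use (5.1). ∎

The next lemma is a particle analogue of the moment bound of Carlen, Carvalho and Lu [CCLu].

**Lemma 5.2.** Fix $\eta>0$ and let $R\ge N^\eta$. The probability that $|V_i(t)|>R$ for some $i$ and some $t\le N^3$ is negligible.

*Proof.* Work on $\mathcal K$. Fix $k\ge8$, and put $R_1=R^{3/4}$ and $G=R_1^k+m_k(\mu)$. For a pair with $|z|=|v_i-v_j|\le1$, let $u=\frac12(v_i+v_j)$ and
$$G_{ij}=R_1^k+\frac1N\Big(\langle u\rangle^k+\sum_{l\ne i,j}\langle v_l\rangle^k\Big)\asymp G.$$
Call the pair *close* if $|z|\le1$ and $|z|^2\langle u\rangle^{k-2}\le G_{ij}$. A collision of the pair does not change whether it is close.

*Close pairs.* Let $\mathcal J_t$ be the sum of the jumps of $\log G$ caused by close pairs. By (2.1), each such jump is at most $C\theta|z|^2\langle u\rangle^{k-2}/(NG)\le C/N$. So Lemma 5.1 applies to $J=cN\mathcal J$, and
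$$\dot\Gamma\lesssim N\,(m_{k-2}/G)^2\le NR_1^{-4}=NR^{-3}.$$
Apply the lemma on consecutive time intervals of length $R^3$ covering $[0,N^3]$. Outside an event of negligible probability, $\mathcal J$ has bounded oscillation on each of them. Then
$$U_t=\int_0^te^{-(t-r)/R^3}d\mathcal J_r\quad\text{satisfies}\quad|U_t|\le C_2\ \text{ on }[0,N^3].$$

*Other pairs.* Consider a pair with $|z|\le1$ that is not close. By (2.1), its term in the drift of $G$ is at most a constant times
$$|z|^{-1}\langle u\rangle^{k-2}\lesssim G^{-1/2}\langle u\rangle^{3k/2-3}\lesssim G^{-1/2}\langle v_i\rangle^{k-4}\langle v_j\rangle^{k/2+1}.$$
Since $m_{k/2+1}\le(m_2m_k)^{1/2}$, the average over pairs is $O(m_{k-4})$. With Lemma 2.1, the total drift of $G$ due to pairs that are not close is at most $C-c\,m_{k+\gamma}$.

*Conclusion.* Stop the process when $\max_i|V_i|>R$ or $|U|>C_2$. The process $Ge^{-U}$ does not jump when a close pair collides. Before the stopping time $m_{k+\gamma}\gtrsim R^\gamma m_k$, so the drift of $Ge^{-U}$ is at most
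$$e^{-U}\big(C-cR^\gamma m_k+C_2R^{-3}G\big)\lesssim R_1^k$$
for large $R$, because $\gamma>-3$. If a speed exceeds $R$, then $G\ge R^k/N$. By Markov's inequality, the probability of stopping for that reason before time $N^3$ is $O(N^4R^{-k/4})$. Since $k$ is arbitrary, the lemma follows. ∎

## 6. The main estimate, for $t\le N^3$

Fix $\ell\ge0$, and put $W=\langle v\rangle^\ell$ and $h_t=\mu_t-f_t$. Throughout, $N$ is large.

### 6.1 Parameters and test functions

By (1.1) we can choose $a$ with $\max(1,2-2s)<a<\min(2,4+\gamma)$. Put
$$\omega=1-(a-3-\gamma)_+-(3-a-2s)_+ .$$
Each positive part is less than $1$. If both are nonzero, their sum is $-\gamma-2s<1$. So $0<\omega\le1+\gamma+2s$. Let $\kappa=\min(\frac\omega{100},\frac{a-1}2)$, and take $\beta$ and $\zeta$ from Lemma 2.2. Note that $\kappa<2s$ and $\zeta<4$.

Let $\Lambda\in[N^{1/4},2N^{1/4})$ be a power of $2$, and let $\lambda$ range over $1,2,4,\dots,\Lambda$. We will often use
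$$\Lambda^{-\gamma-3}\lambda^{2-2s}\le\Lambda^{-\omega}.\tag{6.1}$$
Let $P_\lambda$ be the Fourier projection on $\{|\xi|\le\lambda\}$. Let $\mathcal T_\lambda$ be the set of real functions $\psi=P_\lambda\psi$ with $\|\psi\|_2\le1$.

For $\psi\in\mathcal T_\lambda$ and $r\le t$, set
$$\phi_r=S_{t,r}^*(W\psi),\qquad\varphi_r=(1-\Pi^*)\phi_r,\qquad K_m(r)=\sup_{\psi\in\mathcal T_\lambda}\|\varphi_r\|_{m,-k}.$$
These functions are smooth with polynomial growth, and $\partial_r\phi_r=-L_r^*\phi_r$. The difference $\phi_r-\varphi_r$ is a collision invariant, so $\Delta\phi_r=\Delta\varphi_r$.

We only need $m\in\{\beta,\beta+s,2,2+\beta,4,\zeta\}$. For a fixed large $k$, Proposition 4.1 and duality give
$$K_m(r)\lesssim\lambda^{m-2s\vartheta}(t-r)^{-\vartheta}(1+t-r)^{-2}\qquad\text{if }2s\vartheta\le m.$$
Taking $\vartheta=0$, and then $\vartheta=(1-\frac\kappa{2s})/q$, we obtain
$$K_m\lesssim\lambda^m,\qquad\int_0^tK_m^q\,dr\lesssim\lambda^{qm-2s+\kappa}\quad(q=1,2;\ qm\ge2s).\tag{6.2}$$
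Finally, define $R$ by $R^{2k+12}=\Lambda^\kappa$.

### 6.2 Good times

Call a time $r$ *good* if
$$\|P_\lambda(Wh_r)\|_2\le\lambda^{3/2}\Lambda^{-2+3\kappa}\qquad\text{for all }\lambda\le\Lambda,$$
and *bad* otherwise. Let $\mathfrak b(t)$ be the Lebesgue measure of the set of bad times in $[0,t]$, and let
$$\tau=\inf\{t:\ \max_i|V_i(t)|>R\ \text{ or }\ \mathfrak b(t)\ge N^{-5}\}.$$

**High frequencies.** Fix $\rho\in\mathcal S$ with $\rho\ge\mathbf 1_{B_3}$ and $\hat\rho$ supported in $B_1$, and let $\rho_\lambda=\lambda^3\rho(\lambda\,\cdot)$. At a good time,
$$\|\rho_\lambda*(W\mu)\|_2\lesssim1,\qquad\|\rho_\Lambda*(Wh)\|_2^2\lesssim\Lambda^{-1+6\kappa}.\tag{6.3}$$
We now use Wiener's positivity argument. For each $\xi_0$,
$$|(e^{i\xi_0\cdot}\rho_\Lambda)*(W\mu)|\le\rho_\Lambda*(W\mu).$$
So $|\widehat{W\mu}|^2$ has bounded integral over every ball of radius $c\Lambda$. Summing over a lattice of such balls gives, at a good time,
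$$\|(1-P_\Lambda)(Wh)\|_{H^{-m}}\lesssim\Lambda^{-m}\qquad(m>3/2).\tag{6.4}$$

In particular $\|h\|_{H^{-\beta}}\lesssim\Lambda^{-3/2}$. Before $\tau$, the measure $\mu$ is supported in $B_R$, and $f$ is negligible outside $B_R$. So at good times before $\tau$,
$$\|h\|_{-\beta,j}\lesssim R^j\Lambda^{-3/2}\quad(j\ge0),\qquad m_{10k}(\mu)\lesssim1+\|h\|_{-\beta,10k+2}\lesssim1.\tag{6.5}$$

**Counting pairs.** Let $F\ge0$. Averaging over $x\in B(v,1/\lambda)$ and using $\mu(B(x,3/\lambda))\le\lambda^{-3}\rho_\lambda*(W\mu)(x)$, we get
$$\iint_{|z|\le2/\lambda}F(v)\,d\mu\,d\mu\lesssim\lambda^{-3}\int\big(\rho_\lambda*(W\mu)\big)^2(x)\sup_{B(x,1/\lambda)}F\ dx.\tag{6.6}$$
In particular, $\mu^{\otimes2}(|z|\le2/\lambda)\lesssim\lambda^{-3}$ at good times.

For $q=1,2$, define
$$I_q(r)=\iint_{|z|\le2/\Lambda}\ \sup_{B(v,2/\Lambda)}|D^2\varphi_r|^q\ d\mu_r\,d\mu_r .$$
Let $g(x)=\mathbf 1_{|x|\le R+1}\sup_{B(x,3/\Lambda)}|D^2\varphi_r|$. Sobolev's inequality, used on balls of radius $3/\Lambda$ for the first bound, gives
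$$\|g\|_2\lesssim R^k(K_2+\Lambda^{-2}K_4),\qquad\|g\|_1\lesssim R^{3/2}\|g\|_2,\qquad\|g\|_\infty\lesssim R^kK_{2+\beta}.$$
Now use (6.6) at scale $\Lambda$, the bound $\rho_\Lambda*(W\mu)\le C+|\rho_\Lambda*(Wh)|$, and (6.3). At good times before $\tau$,
$$I_q\lesssim\Lambda^{-3+\kappa}\big[(K_2+\Lambda^{-2}K_4)^q+\Lambda^{-1+6\kappa}K_{2+\beta}^q\big].$$

**Bad times.** At all times before $\tau$ we have $I_q\lesssim N^3$, because $K_m\lesssim\Lambda^4$ and all speeds are at most $R$. The same crude bound holds for the integrands of $E_1$ and of the martingale bracket below. Bad times before $\tau$ therefore add $O(N^{-2})$ to these time integrals, which is smaller than each bound we state.

By (6.2), we conclude that on $\{\tau>t\}$,
$$\int_0^tI_1\,dr\lesssim\Lambda^{-3+10\kappa}\lambda^{5/2-2s},\qquad\int_0^tI_2\,dr\lesssim\Lambda^{-3+10\kappa}\lambda^{6-2s}.\tag{6.7}$$

### 6.3 The expansion

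Fix $t\le N^3$ and $\lambda\le\Lambda$. Define a small scale and an error size by
$$\epsilon=\lambda^{-1}\Lambda^{-1-2\kappa},\qquad\mathcal E=\lambda^{3/2}\Lambda^{-2-\kappa}.$$
To a collision associate the measure $\mathsf d=\delta_{v'}+\delta_{v'_*}-\delta_v-\delta_{v_*}$. Let $\mathcal M\in L^2(\mathbb R^3)$ be the compensated sum of $N^{-1}P_\lambda(WS_{t,r}\mathsf d)$ over the collisions with $|z|\ge\epsilon$ at times $r\le t\wedge\tau$. It is the final value of an $L^2$-valued martingale.

**Lemma 6.1.** For every $p<\infty$, the variable $Z_\lambda=\|P_\lambda(WS_{t,0}h_0)\|_2+\|\mathcal M\|_2$ satisfies
$$(\mathbb EZ_\lambda^p)^{1/p}\lesssim\lambda^{3/2+2\kappa}N^{-1/2}.$$

*Proof.* By Proposition 4.1, the first term is $O(\lambda^\beta\|h_0\|_{-\beta,k})$. Here $h_0$ is an average of $N$ independent centred Hilbert-valued variables with all moments finite. This gives the bound for that term.

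The martingale has jumps of size $O(\lambda^\beta R^k/N)$. Since $|\hat{\mathsf d}(\xi)|\lesssim\min(1,\theta|z||\xi|)$, we have $\int b\,|\hat{\mathsf d}|^2d\sigma\lesssim(|z||\xi|)^{2s}$. Therefore
$$\int B\,\|\mathsf d\|^2_{-\beta-s,k}\,d\sigma\lesssim|z|^{\gamma+2s}(\langle v\rangle\langle v_*\rangle)^{2k}\lesssim|z|^{-5/4}+(\langle v\rangle\langle v_*\rangle)^{10k}.$$
At good times, the pair count and a dyadic decomposition give
$$\iint_{|z|\ge\epsilon}|z|^{-5/4}d\mu\,d\mu\lesssim1+\Lambda^{-3}\epsilon^{-5/4}\lesssim1.$$
By (6.5) and (6.2), the predictable bracket is at most
$$CN^{-1}\int_0^tK_{\beta+s}^2\,dr+CN^{-2}\lesssim\lambda^{3+3\kappa}/N.$$
The Burkholder–Rosenthal inequality in Hilbert space concludes. ∎

**Lemma 6.2.** Let $n\ge n(N)$ be large enough, and let $\psi\in\mathcal T_\lambda$. On $\mathcal K\cap\{\tau>t\}$, outside an event of probability $4e^{-2N}$,
$$\big|\langle h_t,W\psi\rangle-\langle h_0,\phi_0\rangle-\langle\mathcal M,\psi\rangle\big|\lesssim\mathcal E.$$

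*Proof.* Apply Itô's formula to $\langle h_r,\phi_r\rangle$. Note that $\langle h,\partial_r\phi\rangle=-2\iint\mathcal A\varphi\ f\otimes h$, and that $\mathcal A^\Lambda$ vanishes for $|z|\le1/\Lambda$. The quantity to be bounded is then $E_1+\dots+E_5$, where
$$\begin{aligned}
E_1&=\int_0^t\langle Q^\Lambda(h_r,h_r),\varphi_r\rangle\,dr,\\
E_2&=-\int_0^t\!\iint\chi(\Lambda z)\,\mathcal A\varphi_r\ f_r\otimes(2\mu_r-f_r)\,dr,\\
E_3&=\int_0^t\!\iint_{|z|\ge\epsilon}\chi(\Lambda z)\,\mathcal A\varphi_r\ d\mu_r\,d\mu_r\,dr,\\
E_4&=\frac1N\sum_{\text{collisions at times }r\le t\text{ with }|z|<\epsilon}\Delta\varphi_r .
\end{aligned}$$
The term $E_5$ is the error made by replacing $B_n$ with $B$ in the compensator of the collisions with $|z|\ge\epsilon$. As $n\to\infty$, $\int(B-B_n)\theta^2d\sigma\to0$ uniformly for $|z|\ge\epsilon$. So $|E_5|\le\mathcal E$ for $n\ge n(N)$, uniformly in $t$, $\lambda$ and $\psi$.

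*The quadratic term.* By (2.3), (6.5) and (6.2),
$$|E_1|\lesssim\Lambda^{(a-3-\gamma)_+}\,\Lambda^{-3+\kappa}\,\lambda^{\zeta-2s+\kappa}\le\lambda^{3/2}\Lambda^{-2-\omega+5\kappa}\le\mathcal E.$$

*Short-range interaction with $f$.* The function $\langle v\rangle^kf_r$ is bounded. So by (2.1), (6.2) and (6.1),
$$|E_2|\lesssim\Lambda^{-\gamma-5}\int_0^tK_{2+\beta}\,dr\lesssim\Lambda^{-\gamma-5}\lambda^{7/2-2s+2\kappa}\le\lambda^{3/2}\Lambda^{-2-\omega+2\kappa}\le\mathcal E.$$

*Intermediate pairs.* For $\epsilon\le|z|\le2/\Lambda$ we have $|z|^{\gamma+2}\lesssim\Lambda^{-\gamma-3}/\epsilon$. By (6.7) and (6.1),
$$|E_3|\lesssim\Lambda^{-\gamma-3}\epsilon^{-1}\int_0^tI_1\,dr\lesssim\lambda^{3/2}\Lambda^{-2-\omega+12\kappa}\le\mathcal E.$$

*The closest pairs.* Apply Lemma 5.1 with
$$w=\mathcal E^{-1}\,\Delta\varphi_r\ \mathbf 1\{|z|<\epsilon,\ |v+v_*|\le2R\}.$$
The indicator is unchanged by the collision, so $w$ is antisymmetric. By (2.1),
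$$|w|\lesssim\mathcal E^{-1}\epsilon^2R^k\lambda^{2+\beta}\le\Lambda^{-\kappa},$$
so $|w|\le1$ for large $N$. On $\{\tau>t\}$ we have $J_t=NE_4/\mathcal E$. Since $\epsilon^{\gamma+4}\le\Lambda^{-\gamma-4}/\lambda$, the bounds (2.1), (6.7) and (6.1) give
$$\Gamma_t\lesssim N\mathcal E^{-2}\epsilon^{\gamma+4}\int_0^tI_2\,dr\lesssim N\mathcal E^{-2}\lambda^3\Lambda^{-4-\omega+10\kappa}\le N.$$
Hence $|E_4|\lesssim\mathcal E$ outside the exceptional event of Lemma 5.1. ∎

### 6.4 Closing the estimate

Each $\psi\in\mathcal T_\lambda$ satisfies $|\partial^\alpha\psi|\le C\lambda^{3/2+|\alpha|}$, with $C$ independent of $\alpha$. Cover $B_R$ by $O((\lambda R)^3)$ cubes of side $1/\lambda$. On each cube, $\psi$ is within $N^{-3}$ of a Taylor polynomial of degree $O(\log N)$. Discretising the coefficients gives a subset of $\mathcal T_\lambda$ that is $N^{-2}$-dense for the norm of $C(B_R)$. Its cardinality is at most
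$$\exp\big(C(\lambda R)^3\log^4N\big)\le e^N.$$

On $\{\tau>t\}$, the maximum of $|\langle h_t,W\psi\rangle|$ over this subset is within $\mathcal E$ of $\|P_\lambda(Wh_t)\|_2$. Take a union bound in Lemma 6.2. On $\mathcal K\cap\{\tau>t\}$, outside an event of negligible probability,
$$\|P_\lambda(Wh_t)\|_2\le Z_\lambda+C\lambda^{3/2}\Lambda^{-2-\kappa}\qquad\text{for all }\lambda\le\Lambda.\tag{6.8}$$

By Lemma 6.1, every $L^p$ norm of the right side is smaller than the threshold defining good times by a factor $O(\Lambda^{-\kappa})$. So $\mathbb P(\mathcal K,\ \tau>t,\ t\text{ bad})$ is negligible, uniformly in $t\le N^3$. Hence
$$\mathbb E\big[\mathbf 1_{\mathcal K}\,\mathfrak b(\tau\wedge N^3)\big]=\int_0^{N^3}\mathbb P(\mathcal K,\ \tau>t,\ t\text{ bad})\,dt$$
is negligible. By Markov's inequality and Lemma 5.2,
$$\mathbb P(\tau\le N^3)\ \text{ is negligible.}\tag{6.9}$$

## 7. Proofs of the results

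### Proof of Theorem 1

We have $\|h_t\|_{-2,\ell}\lesssim1+(\sum_i|V_i|^2)^{\ell/2}$, and the energy is conserved. So we may discard events of negligible probability, and assume that $N$ is large. By Fatou's lemma it suffices to treat the kernel $B_n$ with $n\ge n(N)$.

*Times $t\le N^3$.* By Section 6.4, outside an event of negligible probability, $t$ is good and (6.8) holds. Then (6.4) gives
$$\|h_t\|_{-2,\ell}\lesssim\Lambda^{-2}+\sum_{\lambda\le\Lambda}\lambda^{-2}\|P_\lambda(Wh_t)\|_2\lesssim N^{-1/2}+\sum_{\lambda\le\Lambda}\lambda^{-2}Z_\lambda .$$
Lemma 6.1 concludes, since $\sum_\lambda\lambda^{-1/2+2\kappa}<\infty$.

*Times $t\ge N^3$.* Let $\mathsf E_{ij}$ be the average over all outcomes of a collision of the pair $(i,j)$, with $\sigma$ uniform. On each sphere of fixed momentum and energy, the operator $\frac1N\sum_{i<j}(1-\mathsf E_{ij})$ has a spectral gap bounded below uniformly in $N$ [CCLo, Cap].

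On $\mathcal K$ we have $B_n\ge cN^{-3/2}\mathbf 1_{\theta\le\pi/2}$, and the kernel $\mathbf 1_{\theta\le\pi/2}$ has a spectral gap on $\mathbb S^2$. Comparing Dirichlet forms, our process has a gap of at least $cN^{-3/2}$ on each such sphere in $\mathcal K$.

Let $\bar F^N$ be the mixture of the uniform laws on these spheres, with momentum and energy distributed as at time $0$. By (5.1), the total variation distance between the law of $\mathbf V_t$ and $\bar F^N$ is at most $\mathbb P(\mathcal K^c)+e^{C_0N-cN^{3/2}}$. This is negligible.

The law $\bar F^N$ is realised by $V_i=u+\alpha G_i$, where the $G_i$ are independent standard Gaussians, and $u,\alpha$ are chosen to match the momentum and energy of an independent sample of $f_0^{\otimes N}$. Outside an event of negligible probability, $|u|+|\alpha-1|$ is at most $\frac12$ and has $L^p$ norm $O(N^{-1/2})$. On that set,
$$\Big\|\frac1N\sum\delta_{V_i}-M\Big\|_{-2,\ell}\lesssim\Big\|\frac1N\sum\delta_{G_i}-M\Big\|_{-2,\ell}+|u|+|\alpha-1|,$$
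which is $O(N^{-1/2})$ in $L^p$. Finally, $f_t-M$ is negligible by (4.3). ∎

### Proof of Corollary 2

If $\mu$ and $\nu$ have the same mean and finite second moments, the inequality of Bołbotowski and Bouchitté [BB] states that
$$\mathcal W_2^2(\mu,\nu)\le4\sup\{\langle\mu-\nu,w\rangle:\ \nabla w\text{ is }1\text{-Lipschitz}\}.$$
We may assume $w(0)=0$ and $\nabla w(0)=0$, so that $\|w\|_{2,-4}\lesssim1$. Hence
$$\mathcal W_2^2(\mu,\nu)\lesssim\|\mu-\nu\|_{-2,4}.\tag{7.1}$$

Let $u$ be the mean of $\mu_t^N$, and take $\nu=f_t(\cdot-u)$. Then
$$\mathcal W_2^2(\mu^N_t,f_t)\lesssim\|\mu^N_t-f_t\|_{-2,4}+|u|\langle u\rangle^4.$$
The expectation of the right side is $O(N^{-1/2})$ by Theorem 1. The estimate with $M$ follows from (4.3) and (7.1).

For the marginals we argue as in [HM]. Take an independent sample $(Y_i)$ of law $f_t^{\otimes N}$. Its empirical measure obeys the same bound. Relabel it by an optimal matching with $(V_i)$, breaking ties uniformly. The pairs $(V_i,Y_i)$ are then exchangeable, $(Y_i)$ still has law $f_t^{\otimes N}$, and $\mathbb E|V_i-Y_i|^2\lesssim N^{-1/2}$. Sum over $i\le j$. ∎

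### Proof of Theorem 3

By Theorem 1, Proposition 4.1 and density, we may assume $\psi\in\mathcal T_\lambda$ for a fixed $\lambda$. Take $\ell=0$. Choose $n\ge\max(n(N),N)$ so large that the law of $\mathbf V_t$ is within $1/N$ of $F_t^N$ in total variation.

Since $\sqrt N\mathcal E\to0$, Lemma 6.2 and (6.9) give
$$\sqrt N\langle h_t,\psi\rangle=\sqrt N\langle h_0,\phi_0\rangle+\sqrt N\langle\mathcal M,\psi\rangle+o(1)\quad\text{in probability}.$$
The first term obeys the classical central limit theorem. The second is the final value of a martingale with jumps $O(R^kN^{-1/2})=o(1)$ and bounded bracket
$$\frac12\int_0^{t\wedge\tau}\!\iint_{|z|\ge\epsilon}\int B_n\,(\Delta\phi_r)^2\,d\sigma\,d\mu_r\,d\mu_r\,dr .$$

By (2.1), the function $\int B(\Delta\phi_r)^2d\sigma$ is continuous, grows polynomially, and vanishes like $|z|^{\gamma+4}$ on the diagonal. The bound of Theorem 1, proved above for $B_n$, then shows that the bracket converges in probability to the integral in the statement. This limit is deterministic. By the martingale central limit theorem, the second term is asymptotically Gaussian and independent of the first. ∎
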